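\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{condition}[theorem]{Conditions}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}

\title{On the number of nodal domains on random hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Laplace eigenfunctions near the bottom of the spectrum of a Weil--Petersson random surface of large genus $g$. For eigenvalues up to $\frac14+(\pi-\eta)^2/\log^2g$, we show that every nodal domain has area and first Betti number of order $g$. The number of nodal domains is therefore bounded independently of the genus and of the index of the eigenfunction. We also show that each of the first $g^{1-\eta}$ eigenfunctions has at most $g^\eta$ nodal domains. Both results follow from a Faber--Krahn inequality, with the optimal constant, for domains of arbitrary topology occupying up to a fixed proportion of the surface.
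\end{abstract}

\maketitle

\section{Introduction}

\subsection{The nodal count in large genus}
Let $X$ be a closed, connected, oriented hyperbolic surface of genus $g$, and let $0=\lambda_0<\lambda_1\le\lambda_2\le\dots$ be its Laplace eigenvalues. If $\varphi$ is a real non-constant solution of $\Delta\varphi+\lambda\varphi=0$, its \emph{nodal domains} are the components of $\{\varphi\ne0\}$, and we write $N(\varphi)$ for their number. Courant's theorem gives $N(\varphi)\le j+1$ when $\lambda=\lambda_j$. For a fixed chaotic system and $j\to\infty$, Bogomolny and Schmit \cite{BS} predicted that $N(\varphi)$ does grow linearly in $j$, and Nazarov and Sodin \cite{NS} proved the corresponding law for random spherical harmonics.

Here we let the genus tend to infinity, and sample $X$ from the Weil--Petersson probability measure on moduli space. The spectrum of such a surface is now well understood. Its density converges to that of the hyperbolic plane $\HH$, whose spectrum begins at $\frac14$ \cite{Monk}. Anantharaman and Monk \cite{AM} proved that
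\begin{equation}\label{e:gap}
\mathbb{P}\big(\lambda_1\ge\tfrac14-\epsilon\big)\to1\quad\text{as }g\to\infty,\text{ for every }\epsilon>0.
\end{equation}
A polynomial rate was obtained in \cite{HMT}, and it was recently shown that $\lambda_1>\frac14$ with probability exceeding $0.83$ for large $g$ \cite{HSW}. For the eigenfunctions there are $L^p$ bounds \cite{GLST} and a conjectural random wave model \cite{ABL}.

Random regular graphs suggest that the nodal count should behave in an unusual way at the bottom of the spectrum. In the experiments of Dekel, Lee and Linial \cite{DLL} and of Elon \cite{Elon}, it stays at or near two over a long initial run of eigenvectors. (At the opposite end of the spectrum there are many nodal domains \cite{GMMS}.) We ask whether the count likewise stays bounded on a random surface.

The results above do not answer this. Write $|\cdot|$ for area or length, and $\lambda(D)$ for the bottom of the Dirichlet spectrum of a domain (a connected open set) $D\subsetneq X$. A nodal domain of $\varphi$ has $\lambda(D)=\lambda$. The spectral gap gives $\lambda(D)\ge\lambda_1(1-|D|/|X|)$, which is no constraint, since $\lambda\ge\lambda_1$. It is known that $\lambda(D)>\frac14$ for discs and annuli \cite{Otal,BMM}, and that subsurfaces with short boundary, of length up to a suitable multiple of $\log g$, have such simple topology \cite{MT,NWX}. A nodal domain, however, may have polynomially many handles. We know of no earlier bound above $\frac14$ that applies to such domains.

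\subsection{The main results}
Let $b_1(D)$ denote the first Betti number of $D$. Our first result says that, in a window above $\frac14$, all nodal domains of both signs are macroscopic.

\begin{theorem}\label{t:nodal}
For every $\eta\in(0,1)$ there exist $\delta,\tau_0>0$ such that, for all sufficiently large $g$, the following statements hold with probability at least $1-\eta$, simultaneously for all non-constant eigenfunctions $\varphi$ of $X$.
\begin{enumerate}
\item If $\lambda\le\frac14+(\pi-\eta)^2/\log^2g$, then every nodal domain $D$ of $\varphi$ satisfies
\[
|D|\ge\delta g\qquad\text{and}\qquad b_1(D)\ge\delta g.
\]
In particular $N(\varphi)\le4\pi/\delta$.
\item If $\lambda\le\frac14+\tau^2$ with $0<\tau\le\tau_0$, then
\[
N(\varphi)\le4\pi/\delta+4\pi g\,e^{-(\pi-\eta)/\tau}.
\]
\end{enumerate}
\end{theorem}

In terms of the index, this improves Courant's bound by almost a full power of $g$.

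\begin{corollary}\label{c:index}
Let $\eta\in(0,1)$. With probability tending to one as $g\to\infty$, every eigenfunction with eigenvalue $\lambda_j$, $1\le j\le g^{1-\eta}$, has at most $g^\eta$ nodal domains.
\end{corollary}

A disc of large area $A$ in $\HH$ has first eigenvalue $\frac14+(1+o(1))\pi^2/\log^2A$. The main theorem of the paper states that, to this order, no domain in a random surface has a smaller eigenvalue, unless its area and its topology are both macroscopic.

\begin{theorem}\label{t:FK}
For every $\eta\in(0,1)$ there exist $\delta,A_0>0$ such that, for all sufficiently large $g$, the following holds with probability at least $1-\eta$. If $A\ge A_0$ and $D\subsetneq X$ is a domain with
\[
|D|\le A\qquad\text{and}\qquad\min\{|D|,b_1(D)\}\le\delta g,
\]
then
\begin{equation}\label{e:FK}
\lambda(D)\ge\frac14+\frac{(\pi-\eta)^2}{\log^2A}.
\end{equation}
\end{theorem}

\begin{remark}
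Randomness enters Theorems \ref{t:nodal} and \ref{t:FK} only through two geometric properties of $X$, listed in Conditions \ref{c:cond}. One is a lower bound on the systole, and this is the only reason why the probability is $1-\eta$ and not $1-o(1)$. We use \eqref{e:gap} only for Corollary \ref{c:index}.
\end{remark}

The proof starts from Cheeger's method \cite{Cheeger} of integrating an isoperimetric inequality over the excursion sets of the first Dirichlet eigenfunction $\psi$ of $D$. In $\HH$ perimeter dominates area, and this produces the number $\frac14$. In $X$ the inequality can fail by $2\pi$ for each independent cycle of the excursion set. The gain we seek may be as small as $1/\log^2g$, so these cycles must be counted carefully.

Two facts allow this. First, cycles in a random surface are long, so a set covered by $n$ balls of moderate radius has far fewer than $n$ independent cycles. Second, the excursion sets of $\psi$ admit efficient covers. From any point one can double $\psi$ by moving a bounded distance, except at certain peaks, and each peak creates a definite amount of slack in Cheeger's argument. This slack pays for the cycles near the peaks. All other cycles are close to an excursion set at a much higher level, and their contribution is absorbed by a Hardy inequality.

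\subsection{Bounds in the opposite direction}
The constant $\pi$ in \eqref{e:FK} cannot be increased. This is shown by the first part of the next proposition, which is a case of Cheng's comparison theorem \cite{Cheng}. The second part is a positivity argument of Alon--Boppana type; compare the bound on $\lambda_1$ in \cite{FBP}.

\begin{proposition}\label{p:upper}
Let $X$ be any closed hyperbolic surface and let $R>0$.
\begin{enumerate}
\item Every open metric ball $B\subsetneq X$ of radius $R$ has $|B|\le\pi e^R$ and $\lambda(B)\le\frac14+\pi^2/R^2$.
\item If $\lambda_1\ge\frac14-b^2$ with $0\le b\le\frac12$, and $\pi/R<\tau\le\frac12$, then for an absolute constant $c>0$,
\[
\#\{j\ge1:\lambda_j<\tfrac14+\tau^2\}\ge c\,(1+R)^{-3}e^{-2bR}\big((\tau^2-\pi^2/R^2)|X|-\pi e^R\big).
\]
\end{enumerate}
\end{proposition}

\begin{remark}
Two points are left open. We do not show that the count in Theorem \ref{t:nodal}(1) is exactly two. Nor do we count the eigenvalues in that window, although the spectral density of $\HH$ suggests that there are of order $g/\log^3g$. Proposition \ref{p:upper} supplies many eigenvalues only for $\tau$ slightly above $\pi/\log g$, which is why Corollary \ref{c:index} has $g^\eta$ in place of a constant.
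\end{remark}

\subsection{Summary of the rest of the paper}
Section \ref{s:main} states the geometric conditions and the isoperimetric lemma that we need, and deduces all of the results above from them. Section \ref{s:WP} verifies the conditions for random surfaces. The isoperimetric lemma, which is deterministic, is proved in Section \ref{s:top}.

\section{Proof of the main results}\label{s:main}

By a \emph{subsurface} we mean a compact two-dimensional submanifold with smooth boundary, possibly disconnected. It is \emph{geodesic} if its boundary consists of closed geodesics. Its area is then $2\pi k$, where $-k$ is its Euler characteristic. The following conditions involve a parameter $\sigma\in(0,1]$ and an absolute constant $\delta_0\in(0,1)$, which is fixed in Section \ref{s:WP}.

\begin{condition}\label{c:cond}
The surface $X$ has the following properties.
\begin{enumerate}
\item Every closed geodesic has length at least $\sigma$.
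\item Every geodesic subsurface $Y$ of area $2\pi k$, with $1\le k\le\delta_0g$, satisfies
\[
|\partial Y|\ge\tfrac14\,k\log(g/k).
\]
\end{enumerate}
\end{condition}

\begin{lemma}\label{l:WP}
A Weil--Petersson random surface satisfies Conditions \ref{c:cond} with probability at least $1-C\sigma^2-o(1)$ as $g\to\infty$, where $C$ is an absolute constant.
\end{lemma}

The next lemma bounds the amount by which area can exceed perimeter. Its third part is the important one.

\begin{lemma}\label{l:top}
Let $X$ satisfy Conditions \ref{c:cond} and let $U\subset X$ be a subsurface.
\begin{enumerate}
\item If $U$ lies in a domain $D\subsetneq X$, then $|U|-|\partial U|\le2\pi b_1(D)$.
\item If $|U|\le\sigma$, then $|U|\le|\partial U|$.
\item Suppose that $U$ is covered by $n$ open balls of radius $\rho$, and that $|U|-|\partial U|>2\pi(k-1)$ for an integer $1\le k\le\delta_0g$. Then
\[
k\log(g/k)\le16\rho\,(n+k).
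\]
\end{enumerate}
\end{lemma}

Given Lemma \ref{l:WP}, Theorem \ref{t:FK} follows from the next statement on choosing $\sigma$ small in terms of $\eta$.

\begin{proposition}\label{p:FK}
For $\sigma\in(0,1]$ and $\eta\in(0,1)$ there exist $\delta,A_0>0$ such that the conclusion of Theorem \ref{t:FK} holds on every surface satisfying Conditions \ref{c:cond}.
\end{proposition}

We prepare for the proof with three lemmas. Constants $C$ may depend on $\sigma$ but on nothing else. The hypotheses on $D$ pass to subsurfaces in the form
\begin{equation}\label{e:defect}
|U|-|\partial U|\le2\pi\delta g\quad\text{for every subsurface }U\subset D,
\end{equation}
by Lemma \ref{l:top}(1) if $b_1(D)\le\delta g$, and trivially if $|D|\le\delta g$. We use only \eqref{e:defect} and $|D|\le A$. By exhaustion, we may therefore assume that $D$ is the interior of a connected subsurface with non-empty boundary. We may also assume that $\lambda:=\lambda(D)\le\frac12$, since otherwise \eqref{e:FK} holds for $A_0$ large.

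Let $\psi>0$ be the first Dirichlet eigenfunction of $D$, with $\int\psi^2=1$, extended by zero to $X$. For $0\le t<\max\psi$ set
\[
a(t)=|\{\psi>t\}|,\qquad p(t)=|\{\psi=t\}\cap D|,\qquad e(t)=(a(t)-p(t))_+,\qquad x(t)=1+\log\frac{|D|}{a(t)},
\]
where $p(t)$ is a length. For almost every $t$, the set $\{\psi\ge t\}$ is a subsurface with area $a(t)$ and perimeter $p(t)$. Since $\psi$ is analytic and non-constant in $D$, the function $a$ is continuous and strictly decreasing. Hence
\begin{equation}\label{e:law}
|\{x(\psi)>s\}|=|D|e^{1-s},\qquad s\ge1.
\end{equation}
The proof compares three quantities:
\[
\cD=\int_D\big(|\nabla\psi|-\tfrac12\psi\big)^2,\qquad
\cH=\int_D\frac{\psi^2}{x(\psi)^2},\qquad
\cE=\int_0^{\max\psi}2t\,e(t)\,dt.
\]
Here $\cD$ is the slack in Cheeger's argument, $\cH$ is a Hardy term, and $\cE$ is the loss due to topology. The first lemma combines the coarea formula with the usual Riccati substitution.

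\begin{lemma}\label{l:identity}
Let $\theta:[1,\infty)\to[0,\infty)$ be bounded and Lipschitz. Then, with $\theta$ and $\theta'$ evaluated at $x(\psi)$,
\begin{equation}\label{e:riccati}
\lambda\ge\int_D(|\nabla\psi|-\theta\psi)^2+\int_D(\theta-\theta'-\theta^2)\psi^2-\cE\sup\theta.
\end{equation}
In particular,
\begin{equation}\label{e:two}
\lambda-\tfrac14\ge\cD-\tfrac12\cE\qquad\text{and}\qquad\lambda-\tfrac14\ge\tfrac14\cH-\cE.
\end{equation}
\end{lemma}

\begin{proof}
We have $|\nabla\psi|^2=(|\nabla\psi|-\theta\psi)^2+2\theta\psi|\nabla\psi|-\theta^2\psi^2$. By the coarea formula,
\[
\int_D2\theta\psi|\nabla\psi|=\int2t\,\theta(x(t))p(t)\,dt\ge\int2t\,\theta(x(t))a(t)\,dt-\cE\sup\theta.
\]
By \eqref{e:law}, $\theta(x(t))a(t)=\int_{\{\psi>t\}}(\theta-\theta')$. The last integral over $t$ therefore equals $\int_D(\theta-\theta')\psi^2$, which proves \eqref{e:riccati}. For \eqref{e:two}, take $\theta=\frac12$ and $\theta=\frac12+\frac1{2x}$. In the second case $\theta-\theta'-\theta^2=\frac14+\frac1{4x^2}$.
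\end{proof}

Let $B(y,r)$ denote a closed ball in $X$. Given $R_0\ge1$, we call $y\in D$ a \emph{peak} if $\psi\le2\psi(y)$ on $B(y,2R_0)$.

\begin{lemma}\label{l:peaks}
There is an absolute constant $R_0\ge1$ for which the following hold.
\begin{enumerate}
\item If $\cP$ is a set of peaks with pairwise distances greater than $2R_0$, then $\sum_{y\in\cP}\psi(y)^2\le C\cD$. In particular $(\max\psi)^2\le C\cD$.
\item For all $y\in X$ and $t>0$, we have $\psi(y)\le Ct+C\int_{B(y,1)\cap\{\psi>t\}}\psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
We lift $\psi$ to $\HH$. By Conditions \ref{c:cond}(1), a disc of bounded radius in $\HH$ covers each point of $X$ at most $C$ times.

\textbf{(1)}. The function $v=\psi^4$ is $C^2$, and since $\lambda\le\frac12$,
\[
\Delta v=12\psi^2|\nabla\psi|^2-4\lambda\psi^4\ge12\psi^2|\nabla\psi|^2-2v.
\]
Let $S=\{|\nabla\psi|<0.46\,\psi\}$. Outside $S$ we have $\Delta v\ge\frac12v$, and so everywhere
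\begin{equation}\label{e:sub}
\tfrac12v-\Delta v\le\tfrac52\,v\,\mathbf{1}_S.
\end{equation}
Let $\Phi$ be the radial solution of $\Delta\Phi=\frac12\Phi$ on $\HH$ with $\Phi(0)=1$. It satisfies $\Phi'(r)\ge\frac12\tanh(r/2)$, so we can fix $R_0\ge1$ with $\Phi(R_0)\ge32$.

Let $y$ be a peak, and rescale $\psi$ so that $\psi(y)=1$. Let $\tilde B$ be the disc of radius $R_0$ about a lift of $y$, and let $G\ge0$ be the Dirichlet Green function of $\frac12-\Delta$ on $\tilde B$ with pole at the centre. We have $v\le16$ on $\tilde B$, so Green's formula and \eqref{e:sub} give
\[
1=v(y)\le\frac{16}{\Phi(R_0)}+\frac52\,\|G\|_{L^2(\tilde B)}\Big(\int_{\tilde B\cap S}v^2\Big)^{1/2}.
\]
The singularity of $G$ is logarithmic, so its norm is a finite absolute constant. On $\tilde B\cap S$ we have
\[
v^2\le64\psi^2\le64\cdot625\,\big(|\nabla\psi|-\tfrac12\psi\big)^2.
\]
Undoing the rescaling and projecting to $X$, we obtain
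\[
\psi(y)^2\le C\int_{B(y,R_0)}\big(|\nabla\psi|-\tfrac12\psi\big)^2.
\]
These balls are disjoint for $y\in\cP$, so we may sum. A point at which $\psi$ is maximal is a peak, which gives the last assertion.

\textbf{(2)}. The extension of $\psi$ by zero satisfies $\Delta\psi\ge-\psi$ weakly. The mean value inequality for non-negative subsolutions gives $\psi(y)\le C\int_{B(y,1)}\psi$. Now split the ball according to whether $\psi>t$.
\end{proof}

We come to the central estimate, which shows that the topological loss is small compared with the two gains in \eqref{e:two}.

\begin{lemma}\label{l:loss}
For every $\gamma>0$ there exists $\delta=\delta(\gamma,\sigma)>0$ such that \eqref{e:defect} implies
\[
\cE\le\gamma(\cD+\cH).
\]
\end{lemma}

\begin{proof}
We choose small constants $\epsilon$, $\delta_1$ and $\delta$, in that order. Put $r(t)=\log(g/a(t))$. Since $|D|<4\pi g$, we have $x(t)\le r(t)+4$. By \eqref{e:law}, $\int_{\{\psi>t\}}x(\psi)^2\le5a(t)x(t)^2$. The Cauchy--Schwarz inequality then gives
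\begin{equation}\label{e:CS}
t\,a(t)\le\int_{\{\psi>t\}}\psi\le x(t)\sqrt{5\cH a(t)}.
\end{equation}
We divide the levels into three ranges.

\textbf{1) High levels: $a(t)\le\sigma$.} Here $e(t)=0$ almost everywhere, by Lemma \ref{l:top}(2).

\textbf{2) Intermediate levels: $\sigma<a(t)\le\delta_1g$.} Fix a regular value $t$ in this range and write $r=r(t)\ge\log(1/\delta_1)$. Let $j=\lfloor\epsilon r\rfloor$, which is as large as we wish if $\delta_1$ is small.

We first construct a cover of $\{\psi\ge t\}$. Let $\cP$ be a maximal set of peaks with pairwise distances greater than $2R_0$, chosen independently of $t$. Let $\mathcal{N}_t$ be a maximal subset of $\{\psi\ge2^jt\}$ with pairwise distances greater than $2$. Start from any point with $\psi\ge t$. As long as we are not at a peak, we can double $\psi$ by moving a distance at most $2R_0$. Within $j$ moves we reach either $\{\psi\ge2^jt\}$ or a peak $y'$ with $\psi(y')\ge t$. In the latter case some $y\in\cP$ lies within distance $2R_0$ of $y'$, and $\psi(y)\ge t/2$ because $y$ is a peak. Thus $\{\psi\ge t\}$ is covered by
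\[
n(t):=\#\{y\in\cP:\psi(y)\ge t/2\}+\#\mathcal{N}_t
\]
open balls of radius $\rho=2R_0(j+2)\le6R_0\epsilon r$.

Suppose that $e(t)>0$, and let $k=\lceil e(t)/2\pi\rceil$. Then $k\le(1+1/\sigma)a(t)$. For $\delta_1$ small this implies $k\le\delta_0g$ and $\log(g/k)\ge r/2$. Lemma \ref{l:top}(3) now gives $k\le192R_0\epsilon\,(n(t)+k)$. If $\epsilon\le1/(400R_0)$, we conclude that
\begin{equation}\label{e:handles}
e(t)\le2\pi k\le C\epsilon\,n(t).
\end{equation}

It remains to integrate the two terms in $n(t)$. By Lemma \ref{l:peaks}(1),
\[
\int_0^\infty2t\,\#\{y\in\cP:\psi(y)\ge t/2\}\,dt=4\sum_{y\in\cP}\psi(y)^2\le C\cD.
\]
The unit balls about the points of $\mathcal{N}_t$ are disjoint. Once $2^j$ is large, Lemma \ref{l:peaks}(2) and \eqref{e:CS} therefore give
\[
t\,\#\mathcal{N}_t\le C2^{-j}\int_{\{\psi>t\}}\psi\le C2^{-\epsilon r}r\sqrt{\cH a(t)}.
\]
For an integer $i$, consider the intermediate levels with $i\le r(t)<i+1$. On these $a(t)$ is comparable to $ge^{-i}$, so by \eqref{e:CS} they lie in an interval of length at most $Ci\sqrt{\cH/(ge^{-i})}$. The integral of $t\,\#\mathcal{N}_t$ over them is thus at most $Ci^22^{-\epsilon i}\cH$. Altogether, the intermediate levels contribute to $\cE$ at most
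\begin{equation}\label{e:mid}
C\epsilon\,\cD+C\cH\sum_{i\ge\log(1/\delta_1)-1}i^22^{-\epsilon i}.
\end{equation}

\textbf{3) Low levels: $a(t)>\delta_1g$.} If there are such levels, they form an interval $[0,t_*)$ with $a(t_*)=\delta_1g$. By \eqref{e:defect} and \eqref{e:CS}, they contribute at most
\begin{equation}\label{e:low}
2\pi\delta g\,t_*^2\le10\pi\,\frac{\delta}{\delta_1}\big(4+\log(1/\delta_1)\big)^2\,\cH.
\end{equation}

To finish, choose $\epsilon$ so that the first term of \eqref{e:mid} is at most $\gamma\cD$. Then choose $\delta_1$ so that the second is at most $\frac12\gamma\cH$, and finally $\delta$ so that \eqref{e:low} is at most $\frac12\gamma\cH$.
\end{proof}

\begin{proof}[Proof (Proposition \ref{p:FK})]
Write $Q=\lambda-\frac14$. Let $0<\gamma\le\frac19$, and take $\delta$ from Lemma \ref{l:loss}. Adding the first inequality in \eqref{e:two} to four times the second gives
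\[
5Q\ge\cD+\cH-\tfrac92\cE\ge\tfrac12(\cD+\cH).
\]
Hence $Q>0$, and by Lemmas \ref{l:loss} and \ref{l:peaks}(1),
\begin{equation}\label{e:apriori}
\cE\le10\gamma Q,\qquad(\max\psi)^2\le CQ.
\end{equation}

To obtain the sharp constant we apply \eqref{e:riccati} once more. Set $L=\log A$, $\zeta=\eta/2$ and $\beta=(\pi-\zeta)/(L+1)$, and take
\[
\theta(x)=\tfrac12+\beta\cot\big(\beta\min\{x,L+1\}\big).
\]
If $A_0$ is large then $0\le\theta\le\frac32$. Moreover
\[
\theta-\theta'-\theta^2=
\begin{cases}
\frac14+\beta^2,&x<L+1,\\
\frac14+\beta^2-\beta^2/\sin^2\zeta,&x>L+1.
\end{cases}
\]
By \eqref{e:law}, the set $\{x(\psi)>L+1\}$ has area $|D|/A\le1$. So \eqref{e:riccati} gives
\[
Q\ge\beta^2-\frac{\beta^2}{\sin^2\zeta}(\max\psi)^2-\frac32\cE.
\]
With \eqref{e:apriori}, this becomes
\[
Q\Big(1+15\gamma+\frac{C\beta^2}{\sin^2\zeta}\Big)\ge\beta^2.
\]
Taking $\gamma$ small and $A_0$ large yields $Q\ge(\pi-\eta)^2/L^2$.
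\end{proof}

\begin{proof}[Proof (Theorem \ref{t:nodal})]
We work on the event of Theorem \ref{t:FK}, with $\eta/2$ in place of $\eta$. Let $D$ be a nodal domain of $\varphi$, so that $\lambda(D)=\lambda$.

For (1), take $A=4\pi g$. When $g$ is large, the bound \eqref{e:FK} is incompatible with the hypothesis on $\lambda$. Hence $\min\{|D|,b_1(D)\}>\delta g$.

For (2), take $A=e^{(\pi-\eta)/\tau}$, which exceeds $A_0$ if $\tau_0$ is small. Then \eqref{e:FK} would give $\lambda>\frac14+\tau^2$, and so $|D|>\min\{\delta g,A\}$.

The bounds on $N(\varphi)$ follow because the nodal domains are disjoint and $|X|<4\pi g$.
\end{proof}

\begin{proof}[Proof (Proposition \ref{p:upper})]
The disc of radius $R$ in $\HH$ has area $2\pi(\cosh R-1)\le\pi e^R$. Let $\mu$ be its first Dirichlet eigenvalue. Let $u\ge0$ be the corresponding radial eigenfunction, with unit $L^2$ norm, extended by zero. For a radial function $w(r)/\sqrt{\sinh r}$, the Rayleigh quotient is
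\[
\int_0^R\Big(w'^2+\frac{w^2}4-\frac{w^2}{4\sinh^2r}\Big)dr\Big/\int_0^Rw^2\,dr.
\]
The choice $w=\sin(\pi r/R)$ shows that $\mu\le\frac14+\pi^2/R^2$.

For $y\in X$, let $f_y$ be the function on $X$ obtained by summing the translates of $u$ centred at the lifts of $y$. It is non-negative and satisfies $-\Delta f_y\le\mu f_y$ weakly. Therefore
\begin{equation}\label{e:fy}
\int_X|\nabla f_y|^2\le\mu\int_Xf_y^2,\qquad\int_Xf_y^2\ge1.
\end{equation}
Since $f_y$ vanishes outside the open ball of radius $R$ about $y$, this proves (1).

Let $(\varphi_j)$ be an orthonormal eigenbasis, and let $\omega_\lambda$ be the radial eigenfunction on $\HH$ with eigenvalue $\lambda$ and $\omega_\lambda(0)=1$. Then $\langle f_y,\varphi_j\rangle=u_j\varphi_j(y)$, where $u_j=\int_\HH u\,\omega_{\lambda_j}$. We expand \eqref{e:fy} in this basis and integrate over $y$. With $\lambda'=\frac14+\tau^2\le1$, this gives
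\[
\sum_{\lambda_j<\lambda'}u_j^2\ge\sum_j(\lambda'-\lambda_j)u_j^2\ge(\lambda'-\mu)|X|.
\]
By Cauchy--Schwarz, $u_0^2\le\pi e^R$. For $\lambda\ge\frac14-b^2$ we have the standard bound $|\omega_\lambda(r)|\le C(1+r)e^{(b-1/2)r}$, with $C$ absolute. Hence $u_j^2\le C(1+R)^3e^{2bR}$ for $j\ge1$, and (2) follows.
\end{proof}

\begin{proof}[Proof (Corollary \ref{c:index})]
Apply \eqref{e:gap} and Proposition \ref{p:upper}(2) with
\[
b=\frac\eta4,\qquad R=\Big(1-\frac\eta8\Big)\log g,\qquad\tau=\frac{\pi}{(1-\eta/4)\log g}.
\]
With probability tending to one, at least $c(\eta)g^{1-\eta/2}/\log^5g$ non-zero eigenvalues lie below $\frac14+\tau^2$. For large $g$ this exceeds $g^{1-\eta}$. Now apply Theorem \ref{t:nodal}(2) with any $\eta'\in(0,\eta)$ in place of $\eta$. With probability at least $1-\eta'$, all the corresponding eigenfunctions satisfy
\[
N(\varphi)\le C(\eta')+4\pi g^{\eta/4+\eta'/\pi},
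\]
which is at most $g^\eta$ for large $g$. Since $\eta'$ is arbitrary, the probability tends to one.
\end{proof}

\section{Geodesic subsurfaces}\label{s:WP}

In this section we prove Lemma \ref{l:WP} by Mirzakhani's first moment method \cite{Mir13}. Sharper estimates for subsurfaces of bounded complexity are in \cite{NWX}; we need uniformity up to $k$ of order $g$. All constants here are absolute.

Let $V_{h,n}(\ell)$ be the Weil--Petersson volume of the moduli space of surfaces of genus $h$ with $n$ geodesic boundary components of lengths $\ell=(\ell_1,\dots,\ell_n)$. Write $V_{h,n}=V_{h,n}(0)$ and $V_g=V_{g,0}$. We use the following published results.

\begin{enumerate}
\item[(a)] The probability that $X$ has a closed geodesic shorter than $\sigma$ is at most $C\sigma^2$. There exists $h_0>0$ such that the Cheeger constant of $X$ is at least $h_0$ with probability tending to one \cite[Section 4]{Mir13}.

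\item[(b)] We have $V_{h,n}(\ell)\le e^{(\ell_1+\dots+\ell_n)/2}V_{h,n}$ and $V_{h-1,n+4}\le V_{h,n+2}$ \cite[Section 3]{Mir13}. For fixed $n$, the volume $V_{h,n}$ is comparable to
\[
v(k):=(4\pi^2)^k(k-1)!/\sqrt k,\qquad k=2h-2+n,
\]
by \cite{MZ}. Consequently $V_{h,n}\le Cv(k)$ for all $h$ and $n$, and $V_g\ge c\,v(2g-2)$.

\item[(c)] Fix an ordered system of $m$ disjoint, essential, pairwise non-homotopic simple closed curves, whose complementary components have types $(h_i,n_i)$. By the integration formula of \cite{Mir07}, the expected number of geodesic systems in its mapping class group orbit with total length at most $T$ is at most
\[
\frac{2^m}{V_g}\int_{\ell_1+\dots+\ell_m\le T}\prod_iV_{h_i,n_i}(\ell^{(i)})\,\ell_1\cdots\ell_m\,d\ell.
\]
Here $\ell^{(i)}$ lists the boundary lengths of the $i$-th component. The factor $2^m$ covers the different conventions for $V_{1,1}$.
\end{enumerate}

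\begin{proof}[Proof (Lemma \ref{l:WP})]
By (a), it suffices to show that Conditions \ref{c:cond}(2) holds with probability tending to one.

We first treat geodesic subsurfaces $Y$ with \emph{connected complement} and area $2\pi s$, where $1\le s\le g-1$. Let the components of $Y$ have types $(h_i,n_i)$, and put $k_i=2h_i-2+n_i\ge1$. Then $\sum k_i=s$, and $m=\sum n_i\le3s$. Because the complement is connected, the list of types determines the mapping class group orbit of $\partial Y$, suitably ordered. There are at most $6^s$ such lists. By (b),
\[
\prod_iV_{h_i,n_i}\le C^ss!\qquad\text{and}\qquad\frac{v(2g-2-s)}{v(2g-2)}\le\frac{C}{(g-1)^s}.
\]
Each boundary curve occurs in two volume factors in (c), so the dependence on the lengths costs a factor $e^T$. Also
\[
\int_{\ell_1+\dots+\ell_m\le T}\ell_1\cdots\ell_m\,d\ell=\frac{T^{2m}}{(2m)!}\le e^T.
\]
The probability that some such $Y$ has $|\partial Y|\le T$ is therefore at most $e^{2T}(C_1s/g)^s$. For $T=\frac14s\log(g/s)$ this equals $(C_1\sqrt{s/g})^s$.

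Fix $\delta_2\in(0,1/e)$ with $C_1\sqrt{\delta_2}\le\frac12$. The sum of these probabilities over $1\le s\le\delta_2g$ is $O(g^{-1/2})$. So with probability tending to one,
\begin{equation}\label{e:conn}
|\partial Y|\ge\tfrac14s\log(g/s)
\end{equation}
for all $Y$ as above with $s\le\delta_2g$. We assume this, and also the Cheeger bound in (a).

Now let $Y$ be any geodesic subsurface of area $2\pi k$ with $1\le k\le\delta_0g$, and suppose that $|\partial Y|<\frac14k\log(g/k)$. The complementary components of area at most $|X|/2$ have total area at most
\[
|\partial Y|/h_0\le g\,\delta_0\log(1/\delta_0)/(4h_0).
\]
Add them to $Y$. If $\delta_0$ is small enough, the result is a geodesic subsurface $Y^+$ of area $2\pi s$ with $k\le s\le\delta_2g$. Its complement is the unique component of area greater than $|X|/2$, and $\partial Y^+\subset\partial Y$. Since $s\log(g/s)$ is increasing for $s\le g/e$, this contradicts \eqref{e:conn}.
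\end{proof}

\section{Topological lemmas}\label{s:top}

It remains to prove Lemma \ref{l:top}. As in work on small eigenvalues \cite{Otal,BMM}, we lift a set to the cover determined by its fundamental group. Regard $\pi_1(X)$ as a group of isometries of $\HH$. For a finitely generated subgroup $H$, let $\kappa(H)$ be the area of the convex core of $H\backslash\HH$, with $\kappa(H)=0$ for the trivial group. If $H$ has infinite index then it is free, and $\kappa(H)=2\pi(\operatorname{rank}H-1)_+$. If it has finite index then $\kappa(H)=2\pi(\operatorname{rank}H-2)$. The following inequality is standard.

\begin{lemma}\label{l:cover}
Every subsurface $U\subset H\backslash\HH$ satisfies $|U|\le|\partial U|+\kappa(H)$.
\end{lemma}

\begin{proof}
Suppose that $H$ is non-trivial. It has no parabolic elements, so the complement of the convex core is a union of funnels. These carry the metric $ds^2+\cosh^2s\,dt^2$, where $s$ is the distance to the core. The vector field $\tanh(s)\,\partial_s$, extended by zero over the core, is Lipschitz and has norm at most one. Its divergence is one in the funnels, so the divergence theorem gives the result. If $H$ is trivial we use $\tanh(s/2)\,\partial_s$, where $s$ is the distance to a point.
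\end{proof}

To count the cycles in a union of balls we replace it by a graph. Graphs are finite and embedded in $X$ with piecewise geodesic edges, and loops and multiple edges are allowed. The \emph{excess} of a graph is its number of edges minus its number of vertices. We call a graph \emph{injective} if each of its components is $\pi_1$-injective in $X$.

\begin{lemma}\label{l:graph}
Let $W\subset X$ be a union of $n$ open balls of radius $\rho$. Then there is an injective graph $\Gamma$, with at most $n$ vertices and all edges shorter than $2\rho$, such that every subsurface $U\subset W$ satisfies
\[
|U|\le|\partial U|+2\pi\sum_i\big(\operatorname{excess}\Gamma_i\big)_+,
\]
where the sum is over the components $\Gamma_i$ of $\Gamma$.
\end{lemma}

\begin{proof}
Lift the centres of the balls to $\HH$ and form their Voronoi tessellation, whose cells are compact convex polygons. Let $\tilde W$ be the preimage of $W$. On each Voronoi edge that meets $\tilde W$, choose equivariantly an interior point lying in $\tilde W$. Join it by geodesic segments to the centres of the two adjacent cells. The resulting broken arcs lie in $\tilde W$, are shorter than $2\rho$, and meet only at their endpoints. They form a graph in $\HH$ which descends to an embedded graph $\Gamma\subset W$, whose vertices are the centres.

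A path in $\tilde W$ between two centres can be perturbed to avoid the Voronoi vertices, and it then determines a path in the lifted graph. Hence the components of $\tilde W$ correspond bijectively to those of the lifted graph, and they have the same stabilisers. Let $H_i$ be the image of $\pi_1(\Gamma_i)$ in $\pi_1(X)$. The component of $W$ containing $\Gamma_i$ then embeds in $H_i\backslash\HH$, and Lemma \ref{l:cover} gives
\[
|U|\le|\partial U|+\sum_i\kappa(H_i).
\]

We now delete edges from each $\Gamma_i$ to make it injective. If it is not injective, then some component of $X\setminus\Gamma_i$ is a disc. If $X\setminus\Gamma_i$ has another component, there is an edge with this disc on exactly one side. That edge is homotopic, relative to its endpoints, to the rest of the boundary walk of the disc. Deleting it leaves $\Gamma_i$ connected and does not change $H_i$. Repeating this step, we end in one of two cases.

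In the first case $\Gamma_i$ is injective, and $\kappa(H_i)=2\pi(\operatorname{excess}\Gamma_i)_+$. In the second, $X\setminus\Gamma_i$ is a single disc. Then the excess is $2g-1$ and $\kappa(H_i)=|X|=2\pi(2g-2)$. Deleting one more edge, lying on a cycle, turns the complement into an annulus. This leaves a connected injective graph of excess $2g-2$, so the required bound holds in this case too.
\end{proof}

\begin{proof}[Proof (Lemma \ref{l:top})]
\textbf{(1)}. We may assume that $b_1(D)$ is finite. The group $\pi_1(D)$ is free of rank $b_1(D)$, so its image $H$ in $\pi_1(X)$ has rank at most $b_1(D)$. Since $D$ embeds in $H\backslash\HH$, the claim follows from Lemma \ref{l:cover}.

\textbf{(2)}. Suppose that $|\partial U|<|U|\le\sigma$. Every component of $\partial U$ is then contractible, and so bounds a disc in $X$. By Lemma \ref{l:cover}, these discs have total area at most $|\partial U|$. Any two of them are nested or disjoint. The complement of their union is thus connected, and it avoids $\partial U$. So the discs cover either $U$ or $X\setminus U$. Both sets have area greater than $|\partial U|$, which is a contradiction.

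\textbf{(3)}. Let $\Gamma$ be the graph given by Lemma \ref{l:graph}. The hypothesis implies that $\sum_i(\operatorname{excess}\Gamma_i)_+\ge k$. Deleting an edge that lies on a cycle lowers the excess of its component by one, and preserves connectedness and injectivity. We make such deletions until the sum equals $k$, and then discard the components whose excess is not positive. The remaining graph has at most $n+k$ edges, and hence total length at most $2\rho(n+k)$.

The components of a thin neighbourhood of this graph are disjoint and $\pi_1$-injective. Their Euler characteristics are negative and sum to $-k$. Their boundary curves are essential, and are homotopic to closed walks which together traverse each edge twice. Replace these curves by their geodesic representatives, any two of which are disjoint or equal \cite[Chapter 1]{Buser}. The components are then replaced by regions with geodesic boundary and disjoint interiors. The union of their closures is a geodesic subsurface $Y$ with
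\[
|Y|=2\pi k\qquad\text{and}\qquad|\partial Y|\le4\rho(n+k).
\]
Conditions \ref{c:cond}(2) now gives $k\log(g/k)\le16\rho(n+k)$.
\end{proof}

\end{document}
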